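\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bA}{\mathbb A}
\newcommand{\bF}{\mathbb F}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\im}{im}

\title{Nilpotent connections come from geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
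\subjclass[2020]{14F40, 14G17 (primary); 14D23, 14L15 (secondary)}
\keywords{Gauss--Manin connection, $p$-curvature, derived $F$-zips, finite group schemes}

\begin{document}

\begin{abstract}
Katz proved that Gauss--Manin connections in characteristic $p$ have nilpotent $p$-curvature. We prove the converse. On a smooth affine scheme over a perfect field, every coherent module with an integrable connection of nilpotent $p$-curvature is a direct summand of the de Rham cohomology of a smooth projective family. There is no restriction on the prime, the rank or the exponent of nilpotence, and the base is not shrunk. The main step realizes the $p$-curvature operator by automorphisms of a family of varieties.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Which differential equations come from algebraic geometry? Over the complex numbers, the Gauss--Manin connection of a smooth projective family underlies a polarizable variation of Hodge structure. It is therefore locally free, regular singular and semisimple. Over a number field it satisfies an arithmetic condition as well: almost all of its reductions have nilpotent $p$-curvature \cite{Katz70}. The conjecture of Bombieri and Dwork predicts that, up to extensions, this last condition characterizes the connections of geometric origin (see \cite{Andre}).

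Now let $f\colon X\to S$ be smooth and projective in characteristic $p>0$. The place of the Hodge structure is taken by the Hodge and conjugate filtrations, whose graded pieces are matched by the Cartier isomorphism. When the Hodge sheaves are locally free and the Hodge--de Rham spectral sequence degenerates, this is an $F$-zip in the sense of Moonen and Wedhorn \cite{MW}. Yaylali \cite{Yay} removed both hypotheses by passing to complexes, and so attached a \emph{derived $F$-zip} to every such $f$.

The conjugate filtration of this derived $F$-zip is horizontal, and its graded pieces are Frobenius pullbacks. This is why the Gauss--Manin connection is nilpotent. Once arbitrary families are admitted, one can ask whether geometry imposes any other condition on the direct summands of that connection. We show that over an affine base it does not.

\subsubsection*{The converse to Katz's theorem}

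\begin{theorem}[\textit{cf.} Theorem~\ref{main}]\label{intro main}
Let $S$ be a smooth affine scheme over a perfect field of characteristic $p>0$, and let $M$ be a coherent $\cO_S$-module with integrable connection. The following are equivalent.
\begin{enumerate}
\item The $p$-curvature of $M$ is nilpotent.
\item There are a smooth projective morphism $f\colon X\to S$ and an integer $n$ such that $M$ is a direct summand of $R^nf_*\Omega^\bullet_{X/S}$ with its Gauss--Manin connection.
\end{enumerate}
\end{theorem}

This is the analogue of the Bombieri--Dwork conjecture in a fixed positive characteristic. In particular, a connection on a smooth affine scheme over a number ring is globally nilpotent if and only if almost all of its reductions are summands of Gauss--Manin connections. Since the family may vary with the prime, this does not settle the conjecture in characteristic zero.

The theorem is about direct summands, and this matters because Gauss--Manin connections in characteristic $p$ are far from semisimple. At the generic point of $S$, every nilpotent connection is an iterated extension of trivial ones, so a statement up to extensions would be empty there. A direct summand retains the extensions, the underlying coherent sheaf and all relations among the components of the $p$-curvature.

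\subsubsection*{The $\boldsymbol p$-curvature as a group action}
A nilpotent connection is the cokernel of a matrix acting on a standard connection. The entries of this matrix are polynomials in $p$-th powers of functions and in $p$-curvature operators. On the other hand, quotients by a finite group $\Gamma$ realize cokernels of matrices over the group ring of $\Gamma$. The obstacle is that the $p$-curvature is defined by differentiating $p$ times and is not given by a morphism of varieties. The following result removes this obstacle.

\begin{theorem}[\textit{cf.} Theorem~\ref{universal}]
Let $k$ be algebraically closed, and let $r\geq3$ be prime to $p$. Let $J$ be the connection of rank $r$ over $k(s)$ whose $p$-curvature $\psi$ is a single nilpotent Jordan block. There is a smooth projective variety over $k(s)$ with an action of $(\bZ/p)^3$ whose de Rham cohomology has an equivariant direct summand $J\oplus J$ on which the three generators act by
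\[
\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\c\psi&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\s^p&1\end{pmatrix}
\]
for some $c\in k^\times$.
\end{theorem}

The proof couples two families. On a suitable pencil of hypersurfaces the $p$-curvature $\psi$ has a long Jordan block. On the Moret-Bailly pencil of abelian surfaces the $p$-curvature has square zero, but it is proportional to the action of an endomorphism $e$. Let $u$ be the parameter of the second pencil. We pull back the first pencil along $s+tu$ and take de Rham cohomology in $t$ and $u$. This imposes a linear relation between $t^p\psi$ and $e$. Both $t^p$ and $e$ can be realized by group elements, and we recover $\psi$ from them.

\subsubsection*{Earlier work and remaining questions}
We use Katz's formula for the $p$-curvature \cite{Katz72} and the pencil of Moret-Bailly \cite{MB}. The normal form in Section~\ref{normal forms} is a version of the local Cartier transform of Ogus and Vologodsky \cite{OV}, and the classification over $k(s)$ is due to van der Put \cite{vdP}. The approximation of classifying stacks by projective varieties goes back to Godeaux and Serre \cite{Serre}; we adapt the argument of Antieau, Bhatt and Mathew \cite{ABM}. Related constructions of unexpected de Rham cohomology over a field are due to Petrov \cite{Petrov} and Cheng \cite{Cheng}.

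Our theorem prescribes the connection. It does not prescribe the two filtrations, so it leaves open which families of derived $F$-zips are geometric. We also do not treat non-affine bases, and we make no attempt to minimize $n$.

\subsection*{Structure of this paper}
Section~\ref{sec:overview} recalls what we need about connections and gives two normal forms. In Section~\ref{sec:coefficients} we show that cohomology with coefficients in a Frobenius pullback is, in its lowest degree, cohomology of a variety. Section~\ref{sec:curvature} realizes the $p$-curvature by a group action. Theorem~\ref{intro main} is proved in Section~\ref{sec:proof}.

\subsection*{Assumptions}
The field $k$ is algebraically closed of characteristic $p>0$, except in Theorem~\ref{main}. Families need not have connected fibers. All finite abstract groups below are abelian, so we do not distinguish left and right actions.

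\subsection*{Notation}
\begin{itemize}
\item We put $K=k(s)$, and $F$ denotes the absolute Frobenius.
\item A \emph{connection} on a scheme smooth over $k$ or $K$ is a coherent module with an integrable connection relative to $k$. A \emph{$\Gamma$-connection} is a connection with a horizontal linear action of a finite group $\Gamma$.
\item $H^i(X/T,M)$ is the $i$-th relative de Rham cohomology with coefficients in $M$, with its Gauss--Manin connection. We omit $M$ if it is $\cO_X$.
\item If a finite group of order prime to $p$ acts, a superscript $\chi$ denotes the eigenspace of a $k^\times$-valued character $\chi$.
\end{itemize}

\section{Overview of connections in positive characteristic}\label{sec:overview}

\subsection{The $p$-curvature}
The $p$-curvature of $(M,\nabla)$ is $\psi(D)=\nabla(D)^p-\nabla(D^p)$. It is additive and $p$-linear in the derivation $D$. The operators $\psi(D)$ are $\cO$-linear and horizontal, and they commute. We call $M$ \emph{nilpotent of exponent $\leq r$} if every product of $r$ of them vanishes.

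On a tensor product the $p$-curvature is $\psi\otimes1+1\otimes\psi$. If $h=(h_1,\dots,h_m)$ is a morphism to an open subset of $\bA^m$, then
\begin{equation}\label{chain}
\psi_{h^*M}(D)=\sum_i(Dh_i)^p\,h^*\psi_M(\partial_i).
\end{equation}

\begin{theorem}[Cartier, see {\cite[Theorem 5.1]{Katz70}}]\label{cartier}
Let $Y\to T$ be a smooth morphism in characteristic $p$. Pullback along the relative Frobenius is an equivalence from quasi-coherent modules on $Y^{(p)}$ to quasi-coherent modules on $Y$ with an integrable connection relative to $T$ of $p$-curvature zero. Its inverse takes horizontal sections.
\end{theorem}

A module $F^*C$ will always carry the resulting canonical connection, unless we specify another one.

\subsection{Gauss--Manin connections}

\begin{theorem}[Katz {\cite[Theorem 5.10]{Katz70}, \cite[Theorem 3.2]{Katz72}}]\label{katz}
Let $f\colon X\to S$ be smooth and proper, with $S$ smooth over a perfect field of characteristic $p$.
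\begin{enumerate}
\item The connection $H^n(X/S)$ is nilpotent of exponent $\leq n+1$.
\item Assume that the Hodge sheaves are locally free and that the Hodge--de Rham spectral sequence degenerates. Then $\psi(D)$ lowers the conjugate filtration by one. The induced map
\[
F^*R^qf_*\Omega^j_{X/S}\longrightarrow F^*R^{q+1}f_*\Omega^{j-1}_{X/S}
\]
is, up to sign, the Frobenius pullback of contraction with the Kodaira--Spencer class of $D$.
\end{enumerate}
\end{theorem}

We will also meet smooth stacks $[P/G]$, with $G$ a finite locally free group scheme. Their de Rham cohomology and its connection are defined by means of the \v Cech nerve of a smooth atlas. The Leray, Hodge and conjugate spectral sequences, the K\"unneth formula and the projective bundle formula extend to them by descent, with $\Omega^j$ replaced by the exterior power $\wedge^jL$ of the cotangent complex (see \cite[Section 2]{ABM}). In particular, for such a stack $\pi\colon\cZ\to Y$ smooth over $Y$, the conjugate filtration is horizontal, and its graded pieces are $F^*R\pi_*\wedge^jL_{\cZ/Y}[-j]$ with their canonical connections.

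\subsection{Normal forms}\label{normal forms}

\begin{defi}
Let $J_r$ be the connection on $\bA^1=\Spec k[s]$ given by
\[
J_r=\cO[\theta]/(\theta^r),\qquad \nabla=d+\theta s^{p-1}ds.
\]
\end{defi}

We need one computation. Let $\Theta_i$ be commuting horizontal endomorphisms of a connection, let $s_i$ be functions, and put $\nabla'=\nabla+\sum_i\Theta_is_i^{p-1}ds_i$. Jacobson's formula and the identity $s^{p-1}D^ps-D^{p-1}(s^{p-1}Ds)=(Ds)^p$ give
\begin{equation}\label{twist}
\psi'(D)=\psi(D)+\sum_i(Ds_i)^p\bigl(s_i^{p(p-1)}\Theta_i^p-\Theta_i\bigr).
\end{equation}
In particular, the operator $\psi=\psi(\partial_s)$ on $J_r$ and the operator $\theta$ determine each other by
\begin{equation}\label{invert}
\psi=s^{p(p-1)}\theta^p-\theta,\qquad \theta=-\sum_{j\geq0}s^{p(p^j-1)}\psi^{p^j}.
\end{equation}

\begin{lem}\label{presentation}
Let $S$ be smooth and affine over $k$, and let $s_1,\dots,s_m$ be functions whose differentials generate $\Omega^1_S$. Put $\mathbf J=\bigotimes_is_i^*J_r$, and let $\psi_i$ be the endomorphism of $\mathbf J$ induced by $\psi$ on the $i$-th factor. Every connection $M$ on $S$ which is nilpotent of exponent $\leq r$ is the cokernel of a map $\mathbf J^a\to\mathbf J^b$ whose matrix has entries in $\cO(S)^p[\psi_1,\dots,\psi_m]$.
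\end{lem}

\begin{proof}
Since $\Omega^1_S$ is projective, there are derivations $D_i$ with $D=\sum_i(Ds_i)D_i$ for all $D$. Put
\[
\Theta_i=-\sum_{j\geq0}s_i^{p(p^j-1)}\psi_M(D_i)^{p^j}.
\]
These are commuting horizontal endomorphisms of $M$. They satisfy $\Theta_i^r=0$ and $s_i^{p(p-1)}\Theta_i^p-\Theta_i=\psi_M(D_i)$. By \eqref{twist}, the connection $\nabla-\sum_i\Theta_is_i^{p-1}ds_i$ has $p$-curvature zero. Theorem~\ref{cartier} now provides a finitely generated module $N$ over $\Lambda_S=\cO(S)[\theta_1,\dots,\theta_m]/(\theta_1^r,\dots,\theta_m^r)$ with
\[
M\cong\Bigl(F^*N,\ \nabla^{\mathrm{can}}+\sum_iF^*(\theta_i)\,s_i^{p-1}ds_i\Bigr).
\]
The right-hand side is an exact functor of $N$. It sends $\Lambda_S$ to $\mathbf J$, and it sends multiplication by an element of $\Lambda_S$ to an element of $\cO(S)^p[\theta_1,\dots,\theta_m]$. Apply it to a finite presentation of $N$ and use \eqref{invert}.
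\end{proof}

Put $\Lambda=K^p[\psi]/(\psi^r)$. A connection over $K$ of exponent $\leq r$ is in particular a $\Lambda$-module. The next lemma allows us to find summands while remembering only this structure.

\begin{lem}\label{morita}
Let $Q$ be a $\Gamma$-connection over $K$, nilpotent of exponent $\leq r$. Let $N$ be an indecomposable $\Lambda[\Gamma]$-module which is a direct summand of the $\Lambda[\Gamma]$-module $Q^{\oplus l}$ for some $l$. Then $J_{r,K}\otimes_\Lambda N$ is a direct summand of the $\Gamma$-connection $Q$.
\end{lem}

\begin{proof}
By \eqref{invert}, $J_{r,K}$ is free of rank $p$ over $\Lambda$. The homomorphism
\[
K\langle\partial_s\rangle/(\partial_s^{pr})\longrightarrow\End_\Lambda(J_{r,K})
\]
is a map between free $\Lambda$-modules of rank $p^2$. Modulo $\psi=\partial_s^p$ it is the isomorphism $K\langle\partial_s\rangle/(\partial_s^p)\cong\End_{K^p}(K)$, so it is bijective. Hence $Q\cong J_{r,K}\otimes_\Lambda Q'$ for a $\Lambda[\Gamma]$-module $Q'$, and $Q\cong Q'^{\oplus p}$ as a $\Lambda[\Gamma]$-module. By the Krull--Schmidt theorem, $N$ is a summand of $Q'$.
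\end{proof}

The proof also shows that $J_{r,K}$ is the only connection of rank $r$ over $K$ with $\psi^r=0$ and $\psi^{r-1}\neq0$. It is therefore isomorphic to its dual.

\section{Coefficients and finite group schemes}\label{sec:coefficients}

\subsection{Realizations}
Taking invariants under a $p$-group is not exact. We will therefore always work in the lowest or the highest degree of an eigenspace.

\begin{defi}
Let $T$ be $\Spec K$ or a smooth $k$-scheme. A $\Gamma$-connection $M$ on $T$ is \emph{realized at the bottom} (resp.\ \emph{at the top}) if there are
\begin{itemize}
\item a finite group $\Delta$ of order prime to $p$, a character $\chi$ of $\Delta$ and an integer $n$, and
\item a smooth projective $X\to T$ of constant relative dimension, with an action of $\Gamma\times\Delta$ over $T$ in which $\Gamma$ acts freely,
\end{itemize}
such that $H^i(X/T)^\chi=0$ for $i<n$ (resp.\ $i>n$) and $M$ is a direct summand of the $\Gamma$-connection $H^n(X/T)^\chi$.
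\end{defi}

\begin{lem}\label{operations}
\leavevmode
\begin{enumerate}
\item If a $(\Gamma_0\times\Gamma)$-connection $M$ is realized at the bottom, then so is the $\Gamma$-connection $M^{\Gamma_0}$.
\item If $T$ is the spectrum of a field and $M$ is realized at the bottom, then $M^\vee$ is realized at the top.
\item Realization at the top is preserved by pullback and by restriction to subgroups. If it holds for a $\Gamma$-connection and a $\Gamma'$-connection, it holds for their tensor product as a $(\Gamma\times\Gamma')$-connection.
\item If $M$ is realized at the top by $X$, then the module of coinvariants $M_\Gamma$ is a direct summand of $H^n((X/\Gamma)/T)$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), apply the Hochschild--Serre spectral sequence to $X\to X/\Gamma_0$ and take $\chi$-parts. Part (2) is Poincar\'e duality. For (3), the de Rham complex of $X/T$ has a perfect direct image which satisfies derived base change and the K\"unneth formula. The highest cohomology of a complex commutes with both operations.

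For (4), let $q\colon X\to X/\Gamma$ be the quotient map. Then $q_*\cO_X$ is locally free over $\cO_{X/\Gamma}[\Gamma]$, and the trace identifies its coinvariants horizontally with $\cO_{X/\Gamma}$. This gives a spectral sequence
\[
H_a\bigl(\Gamma,H^b(X/T)^\chi\bigr)\Longrightarrow H^{b-a}\bigl((X/\Gamma)/T\bigr)^\chi.
\]
In total degree $n$ it yields $H^n((X/\Gamma)/T)^\chi\cong(H^n(X/T)^\chi)_\Gamma$.
\end{proof}

\subsection{Approximation of classifying stacks}
In the rest of this section, $\kappa$ is $k$ or $K$, and $Y$ is a smooth projective equidimensional $\kappa$-scheme with an action of a finite group $\Pi$. Let $G$ be a finite locally free group scheme over $Y$ with a compatible action of $\Pi$, and let $BG$ be its classifying stack over $Y$. The following is a relative form of the approximation in \cite{ABM}.

\begin{lem}\label{approximation}
For every integer $w$, there are a smooth projective equidimensional $\kappa$-scheme $X$ with a free action of $\Pi$ and an equivariant morphism $X\to BG$ such that
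\[
H^i(X/\kappa)\cong\bigoplus_{j\geq0}H^{i-2j}(BG/\kappa)\qquad(i\leq w)
\]
as $\Pi$-connections.
\end{lem}

\begin{proof}
Let $\cV_0=\cO_G^\vee\otimes k[\Pi]$ be the regular representation. For $l\gg0$, let $P\to Y$ be the projective bundle of lines in $(\cV_0\oplus\cO_Y)^{\oplus l}$, and let $\rho$ be its relative dimension. In every geometric fiber of $\cV_0$, the vectors with trivial scheme-theoretic stabilizer in $G\rtimes\Pi$ form an open set containing $1\otimes1$. So the complement of the locus $P^\circ\subseteq P$ with trivial stabilizers has codimension $\geq l$.

By \cite[Expos\'e V, Th\'eor\`eme 4.1]{SGA3}, the quotient $q\colon P\to Q$ by $G\rtimes\Pi$ exists and is finite, and it is locally free over the image $Q^\circ$ of $P^\circ$. Thus $Q^\circ$ is smooth. The scheme $Q$ is projective, as one sees by taking norms of sections of an ample line bundle. Put $b=\dim Q-l+1$. By Bertini's theorem, $b$ general hyperplanes cut out a smooth projective subscheme of $Q^\circ$ of dimension $l-1$. Let $X$ be its preimage in $\cP=[P/G]$. It is a $\Pi$-torsor over this subscheme.

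The immersion $X\hookrightarrow\cP$ is cut out by a regular section of $\cL^{\oplus b}$, where $\cL=q^*\cO_Q(1)$ is ample on the fibers of $\cP\to BG$. For $a\geq1$ we have
\begin{equation}\label{bott}
H^i(\cP,\wedge^jL_{\cP/\kappa}\otimes\cL^{-a})=0\qquad(i<\rho).
\end{equation}
Indeed, $\wedge^jL_{\cP/\kappa}$ is filtered by the complexes $\wedge^{j-j'}L_{BG/\kappa}\otimes\Omega^{j'}_{\cP/BG}$. The first factor lies in degrees $\geq0$. By Bott's formula, the direct image of $\Omega^{j'}_{\cP/BG}\otimes\cL^{-a}$ on $BG$ is a vector bundle placed in degree $\rho$.

By the conormal sequence and the Koszul resolution, the cone of $\wedge^jL_{\cP/\kappa}\to\Omega^j_{X/\kappa}$ is a finite extension of complexes
\[
\wedge^{j-a}L_{\cP/\kappa}\otimes\cL^{-a-a'}[a+a'],\qquad 0\leq a\leq j,\quad 0\leq a'\leq b,\quad a+a'\geq1.
\]
By \eqref{bott}, it has no cohomology in degrees below $\rho-j-b$. The Hodge filtration then shows that $H^i(\cP/\kappa)\to H^i(X/\kappa)$ is bijective for $i<\rho-b=l-1-\dim Y$. The projective bundle formula finishes the proof.
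\end{proof}

\subsection{Removing the coefficients}

\begin{prop}\label{coefficients}
Let $\Pi=\Gamma\times\Delta$ with $\Delta$ of order prime to $p$, let $\chi$ be a character of $\Delta$, and let $C$ be a $\Pi$-equivariant coherent sheaf on $Y$. If $H^i(BG/\kappa,F^*C)^\chi=0$ for $i<n$, then the $\Gamma$-connection $H^n(BG/\kappa,F^*C)^\chi$ is realized at the bottom.
\end{prop}

\begin{proof}
We first replace $C$ by a vector bundle. Put $d=\dim Y$ and take $N>n+d+2$. On $Y\times\bP^N$ choose an equivariant resolution
\[
0\to\cE\to\cE_{d-1}\to\cdots\to\cE_0\to C\boxtimes\cO\to0,
\qquad \cE_i=W_i\otimes_\kappa\bigl(\cO_Y(-a_i)\boxtimes\cO(-a_i)\bigr).
\]
Here $\cO_Y(1)$ is ample and linearized, the $W_i$ are representations of $\Pi$, and $a_i>0$. The sheaf $\cE$ is locally free because $C\boxtimes\cO$ has Tor-dimension $\leq d$. The functor $F^*$ is exact. By the Hodge filtration and Bott's formula on $\bP^N$, the de Rham cohomology of $BG\times\bP^N$ with coefficients in $F^*\cE_i$ vanishes in degrees below $N$. Hence, for $i\leq n$,
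\[
H^{i+d}(BG\times\bP^N/\kappa,F^*\cE)\cong\bigoplus_{j\geq0}H^{i-2j}(BG/\kappa,F^*C).
\]
Replacing $(Y,C,n)$ by $(Y\times\bP^N,\cE,n+d)$, we may assume that $C=\cE$ is locally free.

Let $\alpha$ be the Frobenius kernel of the vector group $\Spec\Sym\cE$ over $Y$. The group $\mathbb G_m$ acts on it, with $\cE$ in weight $1$. We determine the weight $1$ part of the Hodge cohomology of $B\alpha$ over $Y$. The cohomology of $\cO$ is computed by the cobar complex, whose $i$-th term is the $i$-th tensor power of the augmentation ideal of $\cO_\alpha$. So its parts of weight $0$ and $1$ are $\cO_Y$ and $\cE[-1]$. The cotangent complex has $F^*\cE$ in degree $0$, of weight $p$, and $\cE$ in degree $1$, of weight $1$. Consequently, the weight $1$ part of the Hodge cohomology consists of one copy of $\cE$ in $H^1(\cO)$ and one in $H^1(L)$.

Only finitely many weights occur in total degrees $\leq n+3$, and they are nonnegative. Choose $m\geq2$ prime to $p$ and larger than all of them, and let $\eta$ be the character $\zeta\mapsto\zeta^p$ of $\mu_m(k)$. The conjugate spectral sequence gives, for $j\leq n+2$,
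\[
H^j(B\alpha/Y)^\eta\cong\begin{cases}F^*\cE&\text{if }j=1,2,\\0&\text{otherwise,}\end{cases}
\]
as equivariant connections.

Now take the $\chi\eta$-part of the Leray spectral sequence of $B(G\times\alpha)\to BG$. Among the rows $j\leq n+2$, only the rows $j=1,2$ can be nonzero, and both are $H^*(BG/\kappa,F^*\cE)^\chi$. So $H^i(B(G\times\alpha)/\kappa)^{\chi\eta}$ vanishes for $i\leq n$, and for $i=n+1$ it is $H^n(BG/\kappa,F^*\cE)^\chi$. Apply Lemma~\ref{approximation} to $G\times\alpha$ and $\Pi\times\mu_m(k)$.
\end{proof}

\begin{lem}\label{constant}
Every finite-dimensional representation $W$ of $\Gamma$ over $k$ is realized at the top over $\Spec k$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{coefficients} with $Y=\Spec k$, $G$ trivial and $F^*C=W^\vee$. Then use Lemma~\ref{operations}(2).
\end{proof}

\section{The $p$-curvature as a group action}\label{sec:curvature}

Fix an integer $r\geq3$ prime to $p$, and put $n=r-1$.

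\subsection{A pencil of hypersurfaces}
Choose $a\geq2$ prime to $p$, and put $d=ra$. Let $\mathbf A$ be the affine space of forms of degree $d$ in $x_1,\dots,x_r$, and let $\mathbf A^\circ$ be the open set of forms with smooth zero locus. Over $\mathbf A^\circ$ we have the family of smooth hypersurfaces $x_0^d+h=0$ in $\bP^{n+1}$, on which $\mu_d(k)$ acts through $x_0$.

By \cite[Expos\'e XI, Th\'eor\`eme 1.5]{SGA7}, the Hodge sheaves of this family are locally free and its Hodge--de Rham spectral sequence degenerates. Moreover, its Hodge cohomology in degrees below $n$ comes from $\bP^{n+1}$. By duality, $\mu_d(k)$ acts trivially outside degree $n$.

Put
\[
h_0(s)=x_1^d+\cdots+x_r^d+s\,(x_1\cdots x_r)^a,
\]
and let $X_s$ be the hypersurface $x_0^d+h_0(s)=0$ over $K$. It is smooth, since the Fermat hypersurface $X_0$ at $s=0$ is smooth.

\begin{lem}\label{hypersurface}
There is a nontrivial character $\chi_1$ of $\mu_d(k)$ such that the $p$-curvature $\psi=\psi(\partial_s)$ of $V=H^n(X_s/K)^{\chi_1}$ satisfies $\psi^r=0$ and $\psi^{r-1}\neq0$.
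\end{lem}

\begin{proof}
Theorem~\ref{katz}(1) gives $\psi^r=0$. Write $X=X_0$, $\bP=\bP^{n+1}$ and $g=(x_1\cdots x_r)^a$. Under the residue isomorphism $\Omega^n_X\cong\cO_X(d-n-2)$, the monomial $x_0^{d-n-2}$ defines a form $\omega$. Its character $\zeta\mapsto\zeta^{d-n-1}$ is nontrivial, and we let $\chi_1$ be the $p$-th power of this character. By Theorem~\ref{katz}(2), it is enough to show that the $n$-fold contraction of $\omega$ with the Kodaira--Spencer class at $s=0$ is nonzero.

Up to sign, this class is the image of $g$ under the boundary map of the normal sequence. So the $n$-fold contraction is, up to sign, the image of $g^n\omega$ under the composite of the boundary maps
\[
\delta_j\colon H^{n-j}\bigl(X,\Omega^j_X(jd)\bigr)\longrightarrow H^{n-j+1}\bigl(X,\Omega^{j-1}_X((j-1)d)\bigr),\qquad j=n,\dots,1,
\]
of the sequences
\[
0\to\Omega^{j-1}_X((j-1)d)\to\Omega^j_\bP(jd)|_X\to\Omega^j_X(jd)\to0.
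\]
Since $n\geq2$, Bott's formula gives $H^{n-j+1}(\bP,\Omega^j_\bP((j-1)d))=0$ for $1\leq j\leq n$. Hence $\ker\delta_j$ is the image of $H^{n-j}(\bP,\Omega^j_\bP(jd))$. This group vanishes for $j<n$. For $j=n$ it equals $H^0(\bP,T_\bP(nd-n-2))$, and by the Euler sequence its image lies in the Jacobian ideal $(x_0^{d-1},\dots,x_r^{d-1})$. The monomial $g^n\omega=x_0^{d-n-2}(x_1\cdots x_r)^{d-a}$ has all exponents $\leq d-2$, so it is not in this ideal.
\end{proof}

\subsection{The Moret-Bailly pencil}
Let $E$ be a supersingular elliptic curve over $k$, and put $A_0=E^2$. The subgroups of order $p$ of the Frobenius kernel $\alpha_p^2\subset A_0$ correspond to the lines in $\operatorname{Lie}A_0$. Dividing by the universal one gives an abelian scheme $A\to\bP^1$, together with isogenies of degree $p$
\[
A_0\times\bP^1\xrightarrow{\ \varphi\ }A\xrightarrow{\ \varphi'\ }A_0^{(p)}\times\bP^1
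\]
whose composite is the relative Frobenius \cite{MB}. Let $\hat\varphi\colon A\to A_0\times\bP^1$ be the isogeny with $\hat\varphi\varphi=p$ and $\varphi\hat\varphi=p$. Put
\[
\nu=\begin{pmatrix}0&1\\0&0\end{pmatrix}\in\End(A_0),\qquad e=\varphi\nu\hat\varphi\in\End(A).
\]
Then $e^2=0$. Let $\cH=H^1(A/\bP^1)$, a vector bundle of rank $4$, and let $u$ be an affine coordinate on $\bP^1$.

\begin{lem}\label{moret}
At the generic point of $\bP^1$, the endomorphism $e^*$ of $\cH$ has rank $1$, and $\psi_\cH(\partial_u)=\lambda e^*$ for some $\lambda\in k(u^p)^\times$.
\end{lem}

\begin{proof}
For an abelian variety over $k$, the first de Rham cohomology is the Dieudonn\'e module of its $p$-torsion \cite{Oda}. So $\varphi^*$ and $\varphi'^*$ have rank $3$ everywhere, and $\cH/\im\varphi'^*$ and $\ker\varphi^*$ are line bundles.

Both $\psi_\cH(\partial_u)$ and $e^*$ factor through a map $\cH/\im\varphi'^*\to\ker\varphi^*$. For the first operator, this holds because constant families have $p$-curvature zero. For the second, it holds because $e\varphi=p\,\varphi\nu$ and $\varphi'e=p\,\nu\varphi'$. It remains to see that neither operator is zero. Their ratio is then a horizontal function, and so it lies in $k(u^p)$.

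Suppose that $e^*$ vanishes at a closed point. Then $e=pe'$ on that fiber, and $e'\varphi=\varphi\nu$. So $\nu$ preserves $\ker\varphi$, which happens at only one point of $\bP^1$.

Suppose that the Kodaira--Spencer class vanishes at a closed point. Then $A$ is constant on the first-order neighborhood of that point. By rigidity of homomorphisms, so is $\varphi$, and hence so is the line $\operatorname{Lie}\ker\varphi$. This is false. Thus $\psi_\cH(\partial_u)\neq0$ by Theorem~\ref{katz}(2).
\end{proof}

The automorphism $1+e$ of $A$ has infinite order, so we pass to the $p$-torsion. Put $G=A[p]\otimes_{\bF_p}\bF_{p^2}$. The group $\bF_{p^2}^\times$ acts on $G$, and so does $\Gamma_0=\bZ/p$, through $1+e$. Let $\chi_2$ be the nontrivial character of $\bF_{p^2}^\times$ given by an embedding $\bF_{p^2}\hookrightarrow k$.

\begin{lem}\label{torsion}
We have $H^0(BG/\bP^1)^{\chi_2}=0$ and $H^1(BG/\bP^1)^{\chi_2}\cong\cH$. The generator of $\Gamma_0$ acts on the latter by $1+e^*$.
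\end{lem}

\begin{proof}
Multiplication by $p$ on $A$ is an $A[p]$-torsor. It defines a smooth proper morphism $A\to BA[p]$, whose base change along the flat cover $\bP^1\to BA[p]$ is $A\to\bP^1$. The Leray spectral sequence gives an exact sequence
\[
0\longrightarrow H^1(BA[p]/\bP^1)\longrightarrow\cH\xrightarrow{\ [p]^*\ }\cH.
\]
Since $[p]^*=0$, the first map is an isomorphism, and it is compatible with endomorphisms. The same argument for $A^2$ shows that $H^1(BG/\bP^1)\cong\cH\otimes_{\bF_p}\bF_{p^2}^\vee$, whose $\chi_2$-part is $\cH$. The action on $H^0(BG/\bP^1)=\cO$ is trivial.
\end{proof}

After a translation of $u$, we may assume that near $u=0$ the operator $e^*$ has rank $1$, the function $\lambda$ is a unit, and the coherent sheaves $H^j(BG/\bP^1)$ for $j\leq4$ are locally free. From now on we write $e$ for $e^*$.

\subsection{Coupling the two pencils}

\begin{defi}
For $c\in k^\times$, let $P_{r,c}$ be the connection $J_r\oplus J_r$ on $\bA^1$, with the action of $\Gamma=(\bZ/p)^3$ whose generators $\gamma_1,\gamma_2,\gamma_3$ satisfy
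\[
(\gamma_1-1)(x,y)=(0,x),\quad(\gamma_2-1)(x,y)=(0,c\psi x),\quad(\gamma_3-1)(x,y)=(0,s^px).
\]
\end{defi}

\begin{theorem}\label{universal}
There are $c\in k^\times$ and a nonempty open subset $U\subseteq\bA^1$ such that $P_{r,c}|_U$ is realized at the top.
\end{theorem}

\begin{proof}
Let $T=\bP^1\times\bP^1$ over $K$, with affine coordinates $t,u$. Let $\mathfrak m=(t,u)$ be the ideal of the origin. Put
\[
R_0=k[t,u]/(t^{2p},u^p),\qquad R=K\otimes_kR_0.
\]
Note that $\mathfrak m^{3p-1}$ maps to zero in $R$.

\smallskip
\emph{Step 1: The variety.}
For $b\gg0$, we regard $h_0(s+tu)$ as a section of $\cO(d,db,db)$ on $\bP^n\times T$. Let $h$ be the sum of this section and a general section of $\mathfrak m^{3p}\cO(d,db,db)$. Away from the fiber over the origin of $T$, the latter sections define an immersion, so the zero locus of $h$ is smooth there by Bertini's theorem. It is also smooth along that fiber, since the fiber $h_0(s)=0$ is itself smooth.

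Let $Y$ be the cyclic cover $x_0^d+h=0$ of $\bP^n\times T$. It is smooth and projective over $K$, flat over $T$, and smooth over a neighborhood $T^\circ$ of the origin. We pull back $G$ to $Y$ along $u$.

\smallskip
\emph{Step 2: The coefficients.}
Define endomorphisms $\tau,\varepsilon$ of $K^3$ by
\[
\tau(z_1,z_2,z_3)=(0,0,z_1),\qquad\varepsilon(z_1,z_2,z_3)=(0,0,z_2).
\]
Every product of two of them is zero. Let $C$ be the skyscraper sheaf $K^3$ at the origin of $T$, on which $t$ acts by $\tau$ and $u$ acts by $0$. We let $\gamma_1,\gamma_2,\gamma_3$ act on $C$ by $1+\tau$, $1+\varepsilon$, $1+s\tau$, and we let the generator $\gamma_0$ of $\Gamma_0$ act by $1+\varepsilon$. Then
\begin{equation}\label{FC}
F^*C=\bigoplus_{0\leq i,j<p}t^iu^jK^3
\end{equation}
is an $R$-module on which $t^p$ acts by $\tau$. The elements $\gamma_0,\dots,\gamma_3$ act on it by $1+\varepsilon$, $1+\tau$, $1+\varepsilon$, $1+s^p\tau$. We denote the pullback of $C$ to $Y$ again by $C$.

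Put $\Delta=\mu_d(k)\times\bF_{p^2}^\times$ and $\chi=\chi_1\chi_2$. The group $\Gamma_0\times\Gamma\times\Delta$ now acts compatibly on $Y$, $G$ and $C$, where all actions not specified so far are trivial. Let $\cZ=BG$ be the classifying stack over $Y$.

\smallskip
\emph{Step 3: The lowest cohomology.}
The $\chi_1$-part of the de Rham cohomology of $Y$ over $T^\circ$ is a vector bundle $\cV$ in degree $n$. We use the K\"unneth formula, Lemma~\ref{torsion} and the local freeness arranged after that lemma. They show that the $\chi$-part of the cohomology of $\cZ$ over $T^\circ$ with coefficients in $F^*C$ vanishes in degrees $\leq n$, and that in degree $n+1$ it is
\[
\cM=\cV\otimes\cH\otimes F^*C.
\]
Since $F^*C$ is supported at the origin, the Leray spectral sequence over $T^\circ$ gives $H^i(\cZ/K,F^*C)^\chi=0$ for $i\leq n$, and
\[
Q:=H^{n+1}(\cZ/K,F^*C)^\chi=\{z\in\cM\mid\nabla(\partial_t)z=\nabla(\partial_u)z=0\}.
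\]
By Proposition~\ref{coefficients} and Lemma~\ref{operations}(1), the $\Gamma$-connection $Q^{\Gamma_0}$ is realized at the bottom.

Write $\psi_s,\psi_t,\psi_u$ for the $p$-curvature operators of $\cM$ in the three coordinate directions, and put $\cM_0=\ker\psi_t\cap\ker\psi_u$. Theorem~\ref{cartier}, applied to $T\to\Spec K$, gives
\begin{equation}\label{copies}
\cM_0^{\Gamma_0}=\bigoplus_{0\leq i,j<p}t^iu^j\,Q^{\Gamma_0}.
\end{equation}
This decomposition respects the actions of $K$, $\psi_s$ and $\Gamma$.

\smallskip
\emph{Step 4: The $p$-curvature of $\cM$.}
The connection $\cV$ is pulled back from $\mathbf A^\circ$ along $h$. The forms $h$ and $h_0(s+tu)$ have the same image over $R$, and so do their first derivatives in $s,t,u$. By \eqref{chain}, the module $\cV\otimes R$ is therefore the base change of $V$ along $K\to R$, $s\mapsto s+tu$, and its $p$-curvature operators in the directions $s,t,u$ are
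\[
\psi,\qquad u^p\psi=0,\qquad t^p\psi.
\]
The $R_0$-algebra automorphism $s\mapsto s+tu$ of $R$ fixes $K^p$, because $(tu)^p=0$. Hence $\cV\otimes R\cong V\otimes_kR_0$ as a module over $\Lambda\otimes_kR_0$.

By Lemma~\ref{moret}, the only nonzero $p$-curvature operator on $\cH\otimes R_0$ is $\lambda e$, in the direction $u$. Here $\lambda$ becomes a constant in $k^\times$, because $u^p=0$ in $R_0$. The $p$-curvature of $F^*C$ is zero. Thus on $\cM$ we have
\begin{equation}\label{operators}
\psi_s=\psi,\qquad\psi_t=0,\qquad\psi_u=\tau\psi+\lambda e,\qquad\gamma_0=(1+e)(1+\varepsilon).
\end{equation}
In particular, $Q$ is nilpotent of exponent $\leq r$.

By Lemma~\ref{hypersurface}, the $\Lambda$-module $V$ has $\Lambda$ as a direct summand. Since $e$ has square zero and constant rank $1$, the module $\cH\otimes R_0$ is $R_0[e]/(e^2)\oplus R_0^2$, with $e=0$ on the second summand. Together with \eqref{FC}, this shows that $\cM$ has a direct summand
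\[
\cM'=\Lambda\otimes_kk[e]/(e^2)\otimes_kk^3=\Lambda^3\oplus e\Lambda^3
\]
for the actions of $\Lambda$, of $\Gamma$ and of the operators \eqref{operators}.

\smallskip
\emph{Step 5: The summand.}
Let $z=z'+ez''\in\cM'$, with $z''=(z_1,z_2,z_3)$. We have
\[
(\gamma_0-1)z=\varepsilon z'+e(z'+\varepsilon z'+\varepsilon z''),
\]
so $z$ is fixed by $\gamma_0$ if and only if $z'=-\varepsilon z''$. In that case
\[
\psi_uz=e(\tau\psi z''-\lambda\varepsilon z'')=e\,(0,0,\psi z_1-\lambda z_2).
\]
Thus $N=\cM'\cap\cM_0^{\Gamma_0}$ is given by $z'=-\varepsilon z''$ and $z_2=\lambda^{-1}\psi z_1$. It is a direct summand of the $\Lambda[\Gamma]$-module $\cM_0^{\Gamma_0}$. The coordinates $(z_1,z_3)$ identify $N$ with $\Lambda\oplus\Lambda$, and $\gamma_1-1$, $\gamma_2-1$, $\gamma_3-1$ send $(z_1,z_3)$ to
\[
(0,z_1),\qquad(0,\lambda^{-1}\psi z_1),\qquad(0,s^pz_1),
\]
respectively. The module $N$ is cyclic over the local ring $\Lambda[\Gamma]$, so it is indecomposable. By \eqref{copies} and Lemma~\ref{morita}, the generic fiber $J_{r,K}\otimes_\Lambda N$ of $P_{r,1/\lambda}$ is a direct summand of $Q^{\Gamma_0}$. It is therefore realized at the bottom.

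By Lemma~\ref{operations}(2), its dual is realized at the top. We have $J_{r,K}^\vee\cong J_{r,K}$, and the $p$-curvature of a dual is minus the transpose. After exchanging the two summands and changing the sign of one of them, the dual becomes the generic fiber of $P_{r,c}$ with $c=-1/\lambda$.

Finally, the realizing variety, the group action, the vanishing of the higher eigenspaces and the direct sum decomposition all spread out over a nonempty open subset $U\subseteq\bA^1$.
\end{proof}

\section{Realization of nilpotent connections}\label{sec:proof}

Call a connection on $S$ \emph{geometric} if it is a direct summand of $H^n(X/S)$ for some smooth projective $X\to S$ and some $n$.

\begin{lem}\label{etale}
Let $\pi\colon S'\to S$ be a finite \'etale surjection of smooth affine schemes over a perfect field, and let $M$ be a connection on $S$. If $\pi^*M$ is geometric, then so is $M$.
\end{lem}

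\begin{proof}
If $X\to S'$ is smooth and projective, then so is $X\to S$, and $H^n(X/S)=\pi_*H^n(X/S')$. So $\pi_*\pi^*M=M\otimes\pi_*\cO_{S'}$ is geometric. Since $\pi$ is \'etale, the map of connections $\cO_S\to\pi_*\cO_{S'}$ is isomorphic to the Frobenius pullback of the underlying map of modules. The latter splits because $S$ is affine. So the map of connections splits, and $M$ is a summand of $\pi_*\pi^*M$.
\end{proof}

\begin{theorem}\label{main}
Let $S$ be a smooth affine scheme over a perfect field $k$ of characteristic $p>0$. A connection $M$ on $S$ is geometric if and only if it is nilpotent.
\end{theorem}

\begin{proof}
Geometric connections are nilpotent by Theorem~\ref{katz}(1). Conversely, let $M$ be nilpotent. A realization over $S_{\bar k}$ descends to $S_{k'}$ for a finite extension $k'/k$. By Lemma~\ref{etale}, we may thus assume that $k$ is algebraically closed. Choose $r\geq3$ prime to $p$ such that $M$ has exponent $\leq r$, and let $U$ and $P=P_{r,c}|_U$ be as in Theorem~\ref{universal}.

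We first move $S$ into a power of $U$, by a trick of Abhyankar. Write $U=\Spec k[s,1/g]$. The function $s+g^{-p}$ has derivative $1$, and its poles on $\bP^1$ are exactly the points outside $U$. So it defines a finite \'etale surjection $U\to\bA^1$. Choose a closed immersion $S\hookrightarrow\bA^m$. Then $S\times_{\bA^m}U^m$ is a finite \'etale cover of $S$, and it is closed in $U^m$. Pullback to it preserves the exponent of $M$. By Lemma~\ref{etale}, we may assume that $S$ is closed in $U^m$, with coordinates $s_1,\dots,s_m$.

By Lemma~\ref{presentation}, $M$ is the cokernel of a matrix $\Phi\colon\mathbf J^a\to\mathbf J^b$ with entries in $\cO(S)^p[\psi_1,\dots,\psi_m]$. After multiplying $\Phi$ by a power of the unit $\prod_ig(s_i)^p$, the entries are polynomials over $k$ in the operators $s_i^p$ and $\psi_i$. Next we use Higman's linearization trick. The block matrices
\[
\Phi_0+\Phi_1\Phi_2\qquad\text{and}\qquad\begin{pmatrix}\Phi_0&\Phi_1\\-\Phi_2&1\end{pmatrix}
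\]
have isomorphic cokernels. Applying this repeatedly to split monomials, we may assume that every entry of $\Phi$ is a $k$-linear combination of $1$, the $\psi_i$ and the $s_i^p$.

By Lemma~\ref{operations}(3), the connection $\mathbf P=\bigotimes_is_i^*P$ is realized at the top, with its action of $\mathbf\Gamma=\Gamma^m$. As a connection, it is the direct sum of $2^m$ copies of $\mathbf J$. Let $\mathbf J_{\mathrm{in}}$ be the tensor product of the first summands of the $s_i^*P$, and let $\mathbf J_{\mathrm{out}}$ be the tensor product of the second summands. Write $\gamma_{j,i}$ for the generator $\gamma_j$ of the $i$-th factor of $\mathbf\Gamma$, and consider the elements
\[
\prod_l(\gamma_{1,l}-1),\qquad c^{-1}(\gamma_{2,i}-1)\prod_{l\neq i}(\gamma_{1,l}-1),\qquad(\gamma_{3,i}-1)\prod_{l\neq i}(\gamma_{1,l}-1)
\]
of $k[\mathbf\Gamma]$. They map $\mathbf J_{\mathrm{in}}$ to $\mathbf J_{\mathrm{out}}$ by $1$, $\psi_i$ and $s_i^p$, respectively, and they kill all other copies of $\mathbf J$. Substituting them into $\Phi$ gives a matrix $\widetilde\Phi$ over $k[\mathbf\Gamma]$ with
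\[
\operatorname{coker}\bigl(\widetilde\Phi\colon\mathbf P^a\to\mathbf P^b\bigr)\cong M\oplus\mathbf J^{(2^m-1)b}.
\]

Let $W$ be the cokernel of $\widetilde\Phi\colon k[\mathbf\Gamma]^a\to k[\mathbf\Gamma]^b$, with $\gamma\in\mathbf\Gamma$ acting by multiplication with $\gamma^{-1}$. The left-hand side above is then the module of coinvariants $(W\otimes_k\mathbf P)_{\mathbf\Gamma}$. By Lemmas~\ref{constant} and~\ref{operations}(3), the $\mathbf\Gamma$-connection $W\otimes_k\mathbf P$ is realized at the top. By Lemma~\ref{operations}(4), its coinvariants are geometric. Hence so is their summand $M$.
\end{proof}

\begin{rem}
Over an algebraically closed field, the proof gives a uniform statement. For fixed $S$ and $r$, there is a single smooth projective family $X_1\to S$ with an action of an elementary abelian $p$-group $\mathbf\Gamma$ that has the following property. Every connection of exponent $\leq r$ is a summand of the cohomology of $(X_1\times_kZ)/\mathbf\Gamma$, for some smooth projective $\mathbf\Gamma$-variety $Z$ over $k$. Indeed, only the representation $W$ depends on $M$.
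\end{rem}

\begin{rem}
The standard sources of classical $F$-zips do not suffice for Theorem~\ref{main}. On $H^1$ of an abelian scheme or of a family of curves, $\psi(D)^2=0$. The condition $\psi(D)^p=0$ is inherited by direct sums, tensor products and subquotients, and it fails for $J_r$ when $r>p$. Moreover, suppose that $M$ is not locally free. Then no family realizing $M$ has both locally free Hodge sheaves and a degenerate Hodge--de Rham spectral sequence. Such a family is outside the scope of \cite{MW}, although it has a derived $F$-zip in the sense of \cite{Yay}.
\end{rem}

\begin{thebibliography}{SGA7}

\bibitem[And]{Andre} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of Mathematics E13, Vieweg, 1989.

\bibitem[ABM]{ABM} B.~Antieau, B.~Bhatt and A.~Mathew, \emph{Counterexamples to Hochschild--Kostant--Rosenberg in characteristic $p$}, Forum Math. Sigma \textbf{9} (2021), e49.

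\bibitem[Che]{Cheng} K.~Cheng, \emph{The Hodge-to-de Rham spectral sequence can be arbitrarily non-degenerate in positive characteristic}, preprint, arXiv:2610.35243.

\bibitem[Ka70]{Katz70} N.~Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES \textbf{39} (1970), 175--232.

\bibitem[Ka72]{Katz72} N.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. \textbf{18} (1972), 1--118.

\bibitem[MW]{MW} B.~Moonen and T.~Wedhorn, \emph{Discrete invariants of varieties in positive characteristic}, Int. Math. Res. Not. (2004), no.~72, 3855--3903.

\bibitem[MB]{MB} L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\bP^1$}, Ast\'erisque \textbf{86} (1981), 109--140.

\bibitem[Oda]{Oda} T.~Oda, \emph{The first de Rham cohomology group and Dieudonn\'e modules}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{2} (1969), 63--135.

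\bibitem[OV]{OV} A.~Ogus and V.~Vologodsky, \emph{Nonabelian Hodge theory in characteristic $p$}, Publ. Math. IH\'ES \textbf{106} (2007), 1--138.

\bibitem[Pet]{Petrov} A.~Petrov, \emph{Non-decomposability of the de Rham complex and non-semisimplicity of the Sen operator}, arXiv:2302.11389.

\bibitem[vdP]{vdP} M.~van der Put, \emph{Differential equations in characteristic $p$}, Compositio Math. \textbf{97} (1995), 227--251.

\bibitem[Ser]{Serre} J.-P.~Serre, \emph{Sur la topologie des vari\'et\'es alg\'ebriques en caract\'eristique $p$}, Symposium internacional de topolog\'ia algebraica, Mexico, 1958, 24--53.

\bibitem[SGA3]{SGA3} M.~Demazure and A.~Grothendieck, \emph{Sch\'emas en groupes I}, Lecture Notes in Math. \textbf{151}, Springer, 1970.

\bibitem[SGA7]{SGA7} P.~Deligne and N.~Katz, \emph{Groupes de monodromie en g\'eom\'etrie alg\'ebrique II}, Lecture Notes in Math. \textbf{340}, Springer, 1973.

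\bibitem[Yay]{Yay} C.~Yaylali, \emph{Derived $F$-zips}, \'Epijournal G\'eom. Alg\'ebrique \textbf{8} (2024), Article no.~5.

\end{thebibliography}

\end{document}
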